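# No percolation at criticality for the zeros of the Gaussian analytic function

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the Boolean model with discs of fixed radius centred at the zeros of the planar Gaussian analytic function. We prove that it does not percolate at its critical radius, so that its percolation probability is continuous. The zeros form a rigid point process which is not positively associated. The Harris–FKG inequality is therefore unavailable, and the usual remedy of slightly increasing the radius gives no information at the critical point. We prove instead a square-root trick that holds without changing the radius. It rests on the observation that a small rotation of the underlying white noise almost always changes the Gilbert graph monotonically, and on a surgery which rearranges the zeros near a pivotal location.

## 1. Introduction

**Heuristic.** Let $\zeta_0,\zeta_1,\dots$ be independent standard complex Gaussian variables, and let $\Phi$ be the zero set of $\sum_k\zeta_kz^k/\sqrt{k!}$. Write $C(\Phi,r)$ for the union of the closed discs of radius $r$ centred at the points of $\Phi$. Let $\theta(r)$ be the probability that the origin lies in an unbounded component of $C(\Phi,r)$, and put $r_c=\inf\{r:\theta(r)>0\}$. The zeros repel each other, but their correlations decay quickly. One therefore expects repulsion to move the critical radius without changing the nature of the transition. In particular, the transition should be continuous, as it is for the Poisson process.

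**The question.** Błaszczyszyn and Yogeshwaran [BY] name $\Phi$ as a motivation for their study of percolation on point processes that cluster less than the Poisson process, but their comparison results do not cover it. Ghosh, Krishnapur and Peres [GKP] proved that $0<r_c<\infty$ and that the supercritical cluster is unique. To our knowledge, the behaviour at $r_c$ has remained open.

**Theorem 1.1.** *Almost surely, every component of $C(\Phi,r_c)$ is bounded. The function $\theta$ is continuous on $(0,\infty)$.*

**Obstacles.** The classical planar proofs use positive association through the *square-root trick*: if a union of two increasing events is very likely, then so is one of them. The process $\Phi$ is not positively associated. Points cannot be inserted or deleted either, since the zeros outside a disc determine the number and the sum of the zeros inside [GP].

**A substitute for association.** We write the covariance of two connection events as an integral along a dynamics that rotates the white noise locally by a small angle. One such rotation typically opens or closes at most one edge, so it moves both events in the same direction. Short times therefore contribute an almost non-negative amount. Long times contribute little when the squared influences have a small sum. When they do not, we thin the process slightly until they do, and we show that this thinning can be undone at a bounded cost.

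**Related work.** For Poisson discs, continuity is due to Alexander [A]; see [ATT] for random radii. Without association, Beffara and Gayet [BG] treat perturbations of associated models. Muirhead, Rivera and Vanneuville [MRV] locate the threshold of planar Gaussian level sets by sprinkling, that is, by changing the parameter.

We use several known ideas. Pivotal probabilities are compared by local modification as in Aizenman and Grimmett [AG], and across scales as in [DGRS]. Lemma 3.2 is a form of Lipschitz percolation [DDGHS]. Semigroup proofs of correlation inequalities appear in [HP]. The long-time estimate adapts the theorem of Benjamini, Kalai and Schramm [BKS], following the interpolation proof in [R], and (3.3) is a version of Talagrand's inequality [Ta]. The geometric argument of Lemma 5.2 is that of Duminil-Copin, Sidoravicius and Tassion [DST]; see also [T].

**Summary of results.**

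- Pivotal probabilities at all scales are controlled by linear functionals of the event (Proposition 3.5).
- Connection events with small influences are approximately positively correlated (Proposition 4.1).
- The square-root trick holds at a fixed radius, up to a bounded enlargement of the sets involved (Proposition 4.2).
- If $C(\Phi,r)$ percolates, then so does $C(\Phi,r')$ for some $r'<r$ (Section 5).

**Paper organization.** Section 2 introduces the notation and the stability estimates. Section 3 compares pivotal probabilities, and Section 4 proves the square-root trick. Theorem 1.1 is proved in Section 5. The surgery is carried out in the Appendix.

## 2. Notions and notation

### 2.1. Gaussian zeros

We rescale the plane so that the radius under study equals $2$. Then, for some $\kappa>0$, $\Phi$ is the zero set of
$$F(z)=e^{-\kappa|z|^2/2}\sum_k\zeta_k(\sqrt\kappa z)^k/\sqrt{k!}.$$
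Constants $c,C>0$ depend only on $\kappa$ unless stated otherwise. We write $B(x,R)$ for closed balls and $\Lambda_n=[-n,n]^2$. We use three known facts.

- **(G1)** The law of $\Phi$ is invariant under isometries and ergodic under translations [HKPV].
- **(G2)** Its joint intensities of order at most four are bounded [NS].
- **(G3)** The zeros outside a disc determine the number and the sum of those inside. Given the outside, the law of the inside zeros is equivalent to Lebesgue measure on the configurations with this number and sum [GP].

Call $G$ *weighted* if $e^{\kappa|z|^2/2}G(z)$ is entire. The *magnetic translations* $G\mapsto e^{-i\kappa\operatorname{Im}(z\bar w)}G(z+w)$ preserve weighted functions and the law of $F$. Put
$$\Pi g(z)=\frac\kappa\pi\int e^{\kappa z\bar w-\kappa|z|^2/2-\kappa|w|^2/2}g(w)\,dw .$$
The kernel has modulus $(\kappa/\pi)e^{-\kappa|z-w|^2/2}$, and $\Pi G=G$ for weighted $G$ of polynomial growth. We realize $F=\sqrt{\pi/\kappa}\,\Pi W$ with $W$ a complex white noise.

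*Sites* are the centres $y$ of the unit squares $Q_y$ with integer corners. Let $W_y$ be the restriction of $W$ to $Q_y$, let $F_y$ be its contribution to $F$, and put
$$M_y=\sup_z e^{\kappa|z-y|^2/4}|F_y(z)|.$$
The sub-mean value inequality gives $\mathsf EM_y<\infty$. Thus the $M_y$ are i.i.d. norms of centred Gaussian vectors in a separable Banach space. They have Gaussian tails, and $\mathsf P(M_y<t)>0$ for all $t>0$.

We also allow an auxiliary thinning. Given numbers $u_y\in[0,1/2]$, the square $Q_y$ is *deleted* if $U_y<u_y$, where the $U_y$ are independent and uniform on $[0,1]$. The pairs $b_y=(W_y,U_y)$ are called *blocks*. We write $\mathsf P_u$ when $u$ matters, and $\mathsf E_B$ for integration over the blocks in $B$.

### 2.2. Connection events

A triple $(D,X,Y)$ of closed sets with sides on grid lines is *admissible* if $D$ is a rectangle, $X\subset D$ is a square, $\operatorname{dist}(X,Y)$ is at least $10$ and at least the side of $X$, and $Y$ has one of two types.

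- **Type I.** $Y$ is a union of one, two adjacent, or four half-planes, with distinct axis-parallel normals, whose boundary lines cross $D$.
- **Type II.** $Y=[n,\infty)\times[a,b]$, where $a<b$ and $\{n\}\times[a,b]$ lies in the right side of $D$.

A zero is *usable* if it lies in $D$ and its square is not deleted. Let $O$ be the union of the discs of radius $2$ around usable zeros. A set *connects* if it has a connected subset meeting both $X$ and $Y$. Put
$$A=A(D,X,Y)=\{O\text{ connects}\},\qquad f=\mathbf 1_A .$$
The event $A'=A(D,X,Y')$ is *compatible* with $A$ if $Y\cup Y'$ is admissible and one of the following holds: $Y,Y'$ have type I and no common normal, or they have type II and their intervals overlap in length at least $10$. All constants below are uniform over such pairs.

The *clearance* of $z$ is the minimum of its distance to the grid lines and of $|\operatorname{dist}(z,Z)-2|$ for $Z=X,Y,Y'$. A *$\delta$-critical object* is a zero of clearance at most $\delta$, or a pair of zeros with $\big||a-a'|-4\big|\le\delta$. The *margin* $\mu(a)$ of a zero is one third of the minimum of $1/10$, its clearance, and all the numbers $\big||a-a'|-4\big|$.

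Define $O^\pm$ as $O$, with radii $2\pm\mu(a)$. The discs of $O^-$, $O$ and $O^+$ have the same intersections with each other and with $X,Y$. A point within $\mu(a)$ of $a$ lies in the same square as $a$, and its disc lies between the two modified discs. Following chains of discs, we get
$$\begin{aligned}O^+\cup B(x,R)\text{ connects}&\ \Rightarrow\ O^-\cup B(x,R+5)\text{ connects},\\ O^+\setminus B(x,R+5)\text{ connects}&\ \Rightarrow\ O^-\setminus B(x,R)\text{ connects}.\end{aligned}\tag{2.1}$$
The ball $B(x,R)$ is *pivotal* if $O\cup B(x,R)$ connects and $O\setminus B(x,R)$ does not. Let $V_x(R)$ be the indicator of this event. It increases with $R$ and vanishes if $\operatorname{dist}(x,D)>R+2$.

### 2.3. Stability

A weighted function $G$ is *$(t,\delta)$-stable at $y$* if the set $Z=\{z\in B(y,30):|G(z)|\le t\}$ satisfies:

1. every connected subset of $Z$ has diameter at most $\delta$;
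2. all $z,w\in Z$ have clearance greater than $10\delta$, and $\big||z-w|-4\big|>10\delta$.

We always take $\delta<1/100$. If $F$ is stable at $y$, its zeros in $B(y,10)$ have margin at least $3\delta$. Rouché's theorem, applied in each component of $\{|G|<t\}$, gives the following.

**Lemma 2.1.** *Suppose that $G$ satisfies condition 1, and that $E$ is weighted on $B(y,30)$ with $|E|<t$ there. Then the zeros of $G$ and $G+E$ near $B(y,10)$ can be matched, with multiplicity, so that each moves by at most $\delta$.*

**Lemma 2.2.** *(a) For small $\varepsilon$ and $\varepsilon^{4/5}\le\delta\le\varepsilon^{1/2}$, condition 1 fails for $F$ at $(4\varepsilon,\delta)$ with probability at most $C(\varepsilon/\delta)^4\log^4(1/\varepsilon)$.*

*(b) A ball of radius $R\ge1$ contains a $\delta$-critical object with probability at most $CR^2\delta$, and two of them with probability at most $CR^4\delta^2$.*

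*Proof.* Part (b) follows from (G2). For (a), we may assume $|F|\le\Lambda:=\log(1/\varepsilon)$ on $B(y,32)$, since the contrary has probability at most $Ce^{-c\Lambda^2}$.

Let $g_p$ be the entire function associated with the magnetic translate of $F$ by $p$. If condition 1 fails, then $|F|\le4\varepsilon$ at two points $z,z'$ at distance $\delta$. Taylor's formula then gives
$$|g_p(0)|\le C\Lambda\varepsilon,\qquad |g_p'(0)|\le C\Lambda\varepsilon/\delta\qquad\text{for all }p\in B(z,\delta).$$
For fixed $p$ these are independent Gaussian variables, so both bounds hold with probability at most $C\Lambda^4\varepsilon^4/\delta^2$. Apply Markov's inequality to the area of the set of such $p$. ∎

For integers $\ell$ put
$$\varepsilon_\ell=e^{-\ell^{3/2}},\qquad \delta_\ell=\varepsilon_\ell^{2/3},\qquad F^{y,\ell}=\sum_{|w-y|\le\ell}F_w .$$
The *bad event* $\mathsf B(y,\ell)$ occurs if $M_y>\ell^2$ or if $F^{y,\ell}$ is not $(2\varepsilon_\ell,\delta_\ell)$-stable at $y$. It depends only on the blocks in $B(y,\ell)$. A point $z$ is *$L$-regular* if no $\mathsf B(y,\ell)$ with $\ell\ge\max(L,|y-z|)$ occurs. Let $L_0$ be a large constant.

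**Lemma 2.3.** *For $\ell\ge L_0$ we have $\mathsf P(\mathsf B(y,\ell))\le\varepsilon_\ell^{1/2}$. Suppose $z$ is $L$-regular with $L\ge L_0$, and let $\ell=\lceil\max(L,|y-z|)\rceil$. Then $M_y\le\ell^2$, $|F-F^{y,\ell}|\le\varepsilon_\ell$ on $B(y,30)$, and $F$ is $(\varepsilon_\ell,\delta_\ell)$-stable at $y$.*

*Proof.* On $B(y,30)$,
$$|F-F^{y,\ell}|\le\sum_{|w-y|>\ell}M_we^{-\kappa(|w-y|-30)^2/4}.$$
This is at most $\varepsilon_\ell$ except with probability $e^{-c\ell^2}$. It is also at most $\varepsilon_\ell$ when $z$ is regular, since then $M_w\le(2|w-y|+1)^2$ in the sum. This proves the second statement.

For the first, it remains to bound the probability that $F$ is not $(3\varepsilon_\ell,\delta_\ell)$-stable. Condition 1 is covered by Lemma 2.2(a), applied at all nearby sites. Off the zeros $\log|F|$ is superharmonic, so each bounded component of $\{|F|<4\varepsilon_\ell\}$ contains a zero. A failure of condition 2 therefore produces a $12\delta_\ell$-critical object, and Lemma 2.2(b) applies. ∎

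Let $\mathsf H(x,\ell)$ be the union of the $\mathsf B(y,\ell)$ over $|y-x|\le10\ell$. Let $\lambda_x$ be the largest $\ell\ge L_0$ for which $\mathsf H(x,\ell)$ occurs, with $\lambda_x=L_0$ if there is none. Then $\mathsf P(\mathsf H(x,\ell))\le C\varepsilon_\ell^{1/3}$. If $\lambda_x\le R$, every point of $B(x,9R)$ is $(R+1)$-regular.

## 3. Comparison of pivotal probabilities

### 3.1. Decoupling and regular circuits

**Lemma 3.1.** *Suppose $\lambda_x\le R$, and replace the blocks in $B(x,20R)$ by blocks with $M_y\le R^3$. If $f$ changes, then $V_x(40R)=1$ in the old configuration. Moreover,*
$$\mathbf 1\{\lambda_x\le R\}\,V_x(40R)\le2\,\mathsf E_{B(x,20R)}V_x(50R).\tag{3.1}$$

*Proof.* Near a site $y$ with $|y-x|\ge30R$, the field changes by at most $e^{-c|y-x|^2}$. This is less than the tolerance given by Lemma 2.3. Hence the new occupied set lies between $O^-$ and $O^+$ outside $B(x,35R)$.

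By (2.1), a change of $f$ makes $B(x,40R)$ pivotal. Also by (2.1), if this ball is pivotal in the old configuration, then $B(x,50R)$ is pivotal in the new one. Fresh blocks satisfy $M_y\le R^3$ throughout $B(x,20R)$ with probability at least $1/2$, which gives (3.1). ∎

**Lemma 3.2.** *For every $K$ there are $K_1,C_K$ with the following property. Take independent variables indexed by the sites. Suppose each ball $B(y,k)$, $k\in\mathbb N$, is declared bad with probability at most $e^{-K_1k}$, according to the variables inside it. Then for all $o$ and $\rho\ge1$, with probability at least $1-C_Ke^{-K\rho}$, there is a compact set $\Omega$ such that:*

- *$B(o,\rho)\subset\Omega\subset B(o,2\rho)$;*
- *$\partial\Omega$ meets no bad ball;*
- *$B(w,|w-z|/4)\subset\Omega$ whenever $z\in\Omega$ and $w\in[o,z]$.*

*Proof.* Take $o=0$, and write $p\preceq z$ if $|p|+|p-z|/2\le|z|$. This is a partial order, and sets that are closed downwards for it have the third property.

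Among the finitely many bad balls meeting $B(0,2\rho)$, choose disjoint ones $B(y_i,k_i)$ whose triples cover them all. Start from $B(0,\rho)$. Whenever an enlarged ball $B(y_i,4k_i)$ meets the current set, add it together with everything below it. If the final set stays in $B(0,2\rho)$, it is a suitable $\Omega$.

Otherwise there is a sequence of $n$ distinct chosen balls with
$$|y_1|\le\rho+4k_1,\qquad |y_n|\ge2\rho-4k_n,\qquad |y_{i+1}|+\tfrac12|y_{i+1}-y_i|\le|y_i|+6(k_i+k_{i+1}).$$
Summing gives $\rho+\frac12\sum|y_{i+1}-y_i|\le16\sum k_i$. Put $K'=K+1$. By independence, such a sequence exists with probability at most
$$C\rho^2e^{-K'\rho}\sum_{n\ge1}\Big(C\sum_{k\ge1}k^2e^{-(K_1-16K')k}\Big)^n .$$
The series converges for large $K_1$. ∎

### 3.2. Surgery

To *rotate* $W_y$ by an angle $\alpha\in[0,\pi/2]$ is to replace it by $\cos\alpha\,W_y+\sin\alpha\,W_y'$, with $W_y'$ an independent copy. A *move* rotates finitely many $W_y$ by prescribed angles and resamples prescribed variables $U_y$. The next result is proved in the Appendix.

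**Proposition 3.3.** *There is $C_0$ such that for every $K$ there is $C'$ with the following property. For every site $x$ and every $R\ge C'$ there exist:*

- *an event $\mathcal G$, depending on the blocks in $B(x,400R)$, with $\mathsf P(\mathcal G^c)\le C'e^{-KR}$;*
- *a list of at most $CR^4$ moves supported in $B(x,800R)$.*

*Whenever $\mathcal G$ occurs, $\lambda_x\le20R$ and $B(x,R)$ is pivotal, one of these moves changes $f$ with conditional probability at least $e^{-C_0R}/C'$.*

It is essential that $C_0$ does not depend on $K$.

### 3.3. Small rotations

Let $\vartheta=\pi/(2m)$ with $m$ a large integer, and assume $\sup u\le\vartheta^2$. A *step at $x$* rotates $W_x$ by $\vartheta$ and resamples $U_x$. Its Markov operator is denoted by $T_x^\vartheta$. Put $R_\vartheta=\lceil\log^{4/5}(1/\vartheta)\rceil$. As $\vartheta\to0$, we have $e^{CR_\vartheta}=\vartheta^{-o(1)}$, while $\varepsilon_{R_\vartheta}$ is smaller than every power of $\vartheta$. In this subsection $R=R_\vartheta$.

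The *table* at $x$ records, for the sites $y,y'\in B(x,3R)$:

- whether $Q_y$ is deleted;
- whether $Q_y$ and $Q_{y'}$ contain zeros at distance at most $4$;
- whether $Q_y$ contains a zero within distance $2$ of $X$, of $Y$, and of $Y'$.

We compute the entries at $y$ from $F^{y,R+1}$, using the lexicographically first site for a pair. The table then depends only on the blocks in $B(x,6R)$. It agrees with the true zeros when $\lambda_x\le R$.

Zeros in one square are adjacent, so the table determines a *pattern*. This is the relation recording which *terminals* are joined by chains of usable zeros in these squares. The terminals are $X$, $Y$, $Y'$ and the squares with $2R<|y-x|\le3R$.

A step is *simple* in either of two cases.

- The pattern is unchanged. We then put $s=0$.
- One pattern strictly contains the other, and deleting a single square with site in $B(x,2R)$ from the larger table gives a pattern contained in the smaller one. We then put $s=1$ if the pattern increases and $s=-1$ if it decreases.

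For other steps put $s=0$.

Suppose that $\lambda_x\le R$ both before and after a simple step. Then nothing in the graph of zeros changes outside $B(x,R+30)$, and $\mathbf 1_A$ and $\mathbf 1_{A'}$ are increasing functions of the pattern. Hence each of them either stays constant or changes by $s$. If $f$ changes, then deleting one square of $B(x,2R)$ destroys $A$ in the configuration where it holds.

**Lemma 3.4.** *A step changes the pattern with probability at most $\vartheta^{4/5-o(1)}$. It fails to be simple with probability at most $\vartheta^{4/3-o(1)}$.*

*Proof.* Outside an event of probability $C\vartheta^2$, we have $\lambda_x\le R$ in both configurations, the deletion status of $Q_x$ is unchanged, and the field changes by less than $\varepsilon=3\vartheta R^2$.

By Lemmas 2.1 and 2.2(a), the zeros in $B(x,4R)$ then move by at most $\delta$, except with probability $\vartheta^{-o(1)}(\varepsilon/\delta)^4$. Only $2\delta$-critical objects can change status. Taking $\delta=\varepsilon^{4/5}$ gives the first bound.

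Now take $\delta=\varepsilon^{2/3}$. Two critical objects occur with probability at most $\vartheta^{-o(1)}\delta^2$. So does a zero within $10\delta$ of one of the at most four points where, in type I, the boundaries of the $2$-neighbourhoods of $Y$ and $Y'$ cross. Elsewhere in $D$, compatibility makes these neighbourhoods locally nested.

In all remaining cases, at most one edge appears or disappears, or one zero changes its usability or its contacts with $X,Y,Y'$ in a single direction. Deleting the square of a zero involved shows that the step is simple. ∎

### 3.4. The main comparison

The operators $T_x^\vartheta$ commute. Their eigenvalues are $\cos^k\vartheta$ on the $k$th Wiener chaos of $W_x$, and $0$ on functions centred in $U_x$. Put $\mathcal L=\sum_x(I-T_x^\vartheta)$ and $P_t=e^{-t\mathcal L}$. We use the two seminorms
$$\|g\|_0=|\mathsf Eg|,\qquad \|g\|_\vartheta^2=\langle g,(1+\mathcal L)^{-1}g\rangle=\int_0^\infty e^{-t}\langle g,P_tg\rangle\,dt .$$
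Both have the following properties.

- If $0\le g\le g'$, then $\|g\|\le\|g'\|$.
- The Markov operators of moves are contractions.
- If $G$ and $g$ depend on disjoint sets of blocks, then $\|Gg\|\le(\mathsf EG^2)^{1/2}\|g\|$.

Write $|\cdot|$ for the $\ell^2$ norm over sites, $\tau_j$ for vertical translation by $j$, and $\mathsf A_J=J^{-1}\sum_{0\le j<J}\tau_j$. For a family $g=(g_x)$, let $N(g)$ denote one of
$$\big|(\|g_x\|_\vartheta)_x\big|\qquad\text{or}\qquad\big|\mathsf A_J(\|g_x\|_0)_x\big|,\quad J\ge1 .$$
With $C_1=C_0+1$, put
$$\Psi=\sup_{R\ge L_0}e^{-C_1R}N(V(R)),$$
which is finite because $D$ is bounded. We write $\Psi_\vartheta$ for the first choice of $N$.

Let $\iota_x$ be the conditional probability, given all blocks, that resampling $b_x$ changes $f$. Let $q_x=\partial\mathsf P_u(A^c)/\partial u_x$, the probability that the deletion status of $Q_x$ decides $A$.

Lemma 3.1 will be used as follows. Modify block $x$ one or more times, and let $\lambda$ be the largest value of $\lambda_x$ among the configurations obtained. Let $\mathsf G_x$ be an event of probability at most $p$, determined by the blocks in $B(x,20\ell)$ and the auxiliary randomness. Then
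$$N\big(\mathsf P(\mathsf G_x,\ \lambda\le\ell,\ f\text{ changes}\mid b)\big)\le2\sqrt p\,e^{50C_1\ell}\,\Psi .\tag{3.2}$$
Summing over the values of $\lambda$ gives $N(\iota)\le C\Psi$.

**Proposition 3.5.** *There is $\vartheta_0>0$ such that the following statements hold.*

*(a) If $\vartheta\le\vartheta_0$ and $\sup u\le\vartheta^2$, then $\Psi_\vartheta^2\le\vartheta^{-5/4-o(1)}$.*

*(b) If $\sup u\le\vartheta_0^2$, then $|\mathsf A_J\mathsf E\iota|\le C|\mathsf A_Jq|$ for all $J$.*

*(c) If $\sup u\le\vartheta_0^2$, there are centred functions $\varphi_x$, bounded by $C$ and depending on the blocks in $B(x,C)$, such that $w_x=\mathsf E(f\varphi_x)$ satisfies $|\mathsf E\iota|+|q|\le C|w|$. Consequently, with $P=\mathsf P_u(A^c)$,*
$$|q|\le CP\sqrt{\log(e/P)}.\tag{3.3}$$

*Proof.* *Step 1: $\Psi\le CN(\iota)$.* Perform a move one site at a time. At a site $y$, compare both the old and the new block with a fresh one. This shows that the conditional probability that the move changes $f$ has seminorm at most $2\sum_y\|\iota_y\|$, where the sum runs over the support of the move.

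Proposition 3.3 and (3.1) now give, for $R\ge C'$,
$$N(V(R))\le CC'e^{C_1R}N(\iota)+\Big(2\sqrt{C'}e^{-KR/2+1000C_1R}+C\sum_{\ell>20R}\varepsilon_\ell^{1/6}e^{50C_1\ell}\Big)\Psi .$$
Take $K=2000C_1+2$. The bracket is at most $1/2$ once $R$ exceeds a constant. Smaller $R$ are covered by monotonicity of $V$, and the claim follows.

*Step 2: resampling by small steps.* Define configurations $b^0=b,\dots,b^m$ by giving block $x$ the noise $\cos(j\vartheta)W_x+\sin(j\vartheta)W'_x$ and, for $j\ge1$, a fresh $U_x$. Each pair $(b^j,b^{j+1})$ has the law of a step, with sign $s_j$. In $b^m$ the block $x$ has been fully resampled.

Let $\mathsf G_x$ be the event that some step is not simple or that more than $\vartheta^{-1/4}$ of the signs are non-zero. Lemma 3.4 and Markov's inequality give $\mathsf P(\mathsf G_x)\le\vartheta^{1/20-o(1)}$. Put
$$h_x=H_xf=\mathsf E\Big(\mathbf 1_{\mathsf G_x^c}\sum_js_j\big(f(b^{j+1})-f(b^j)\big)\Bigm|b\Big).$$
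Off $\mathsf G_x$ and on $\{\lambda\le R_\vartheta\}$, the sum counts the changes of $f$. Therefore $\iota_x\le h_x+e_x$, where
$$e_x=\mathsf P(\mathsf G_x,\ \lambda\le R_\vartheta,\ f\text{ changes}\mid b)+(m+1)\,\mathsf P(\lambda>R_\vartheta,\ f\text{ changes}\mid b).$$
For $\ell>R_\vartheta$, the event $\lambda=\ell$ implies $\mathsf H(x,\ell)$ for one of the $b^j$. Hence (3.2) gives
$$N(e)\le\Big(\vartheta^{1/40-o(1)}+Cm^2\sum_{\ell>R_\vartheta}\varepsilon_\ell^{1/6}e^{50C_1\ell}\Big)\Psi=o(1)\Psi .$$
For $\vartheta\le\vartheta_0$ this error can be absorbed in Step 1, and we obtain $\Psi\le CN(h)$.

*Step 3: conclusions.* (a) For any $g$, the Cauchy–Schwarz inequality gives
$$\mathsf E(H_xg)^2\le2m\vartheta^{-1/4}\langle g,(I-T_x^\vartheta)g\rangle .$$
Let $\mathcal L'$ be the part of $\mathcal L$ outside $B(x,6R_\vartheta)$. It commutes with $H_x$, and $\mathcal L'\le\mathcal L\le\mathcal L'+CR_\vartheta^2$. Hence
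$$\|h_x\|_\vartheta^2\le\mathsf E\big(H_x(1+\mathcal L')^{-1/2}f\big)^2\le\vartheta^{-5/4-o(1)}\langle f,(I-T_x^\vartheta)(1+\mathcal L)^{-1}f\rangle .$$
The last inner products have sum at most $1$, which proves (a).

(b) Take $\vartheta=\vartheta_0$. The deletion property of simple steps gives
$$\mathsf E\iota_x\le2m\sum_{|z-x|\le2R_\vartheta}q_z+\mathsf Ee_x .$$
Absorb the error as before.

(c) Again take $\vartheta=\vartheta_0$. Each $b^j$ has the law of $b$. Thus $\mathsf Eh_x=\mathsf E(f\varphi_x)$ for a local function $\varphi_x$ bounded by $2m$. It is centred because $H_x1=0$. Since $q_x\le\mathsf EV_x(L_0)$, Step 2 with $J=1$ gives the first claim.

For a unit vector $a$, the sum $\sum a_x\varphi_x$ is sub-Gaussian, by Hoeffding's inequality on finitely many sublattices. Its integral over $A^c$ is therefore at most $CP\sqrt{\log(e/P)}$ in absolute value. This proves (3.3). ∎

## 4. Approximate association

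### 4.1. Events with small influences

**Proposition 4.1.** *For every $\eta>0$ there is $\eta'>0$ with the following property. If $A,A'$ are compatible, $\sup u\le\eta'$, and $|\mathsf E\iota|\le\eta'$ for the event $A$, then*
$$\mathsf P_u(A\cap A')\ge\mathsf P_u(A)\mathsf P_u(A')-\eta .$$

*Proof.* Let $f'=\mathbf 1_{A'}$ and $t_0=\vartheta^2$.

*Short times.* We have
$$\langle f,f'\rangle-\langle f,P_{t_0}f'\rangle=\int_0^{t_0}\frac12\sum_x\mathsf E\big[(f(\hat b)-f(b))(f'(\hat c)-f'(c))\big]\,dt .$$
Here $(b,\hat b)$ is a step at $x$. The pair $(c,\hat c)$ is obtained from it by running, for time $t$, the same steps at rate one at every site.

Let $\ell$ be the maximum of $R_\vartheta$ and the four values of $\lambda_x$. Suppose that $\ell=R_\vartheta$, that the step is simple, and that no update occurs in $B(x,20\ell)$. Then the two pairs have the same tables, and the product is non-negative.

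In every other case, an event determined by the blocks and updates in $B(x,20\ell)$ occurs. Its probability $p_\ell$ is at most $\vartheta^{4/3-o(1)}$ for $\ell=R_\vartheta$, and at most $C\varepsilon_\ell^{1/3}$ for larger $\ell$. Apply (3.1) to both $b$ and $c$, with $V'$ referring to $A'$. By independence, the expected negative part of the product is at most
$$4\sum_{\ell\ge R_\vartheta}p_\ell\,\big\langle\mathsf E_{B(x,20\ell)}V_x(50\ell),\,P_t\,\mathsf E_{B(x,20\ell)}V'_x(50\ell)\big\rangle .$$
Integrate, sum over $x$, and use the Cauchy–Schwarz inequality and Proposition 3.5(a). This gives
$$\langle f,f'\rangle\ge\langle f,P_{t_0}f'\rangle-\vartheta^{4/3-5/4-o(1)} .$$
Fix $\vartheta$ so that the error is at most $\eta/2$.

*Long times.* It remains to make $P_{t_0}(f-\mathsf Ef)$ small in $L^2$. Decompose $f-\mathsf Ef$ into joint eigenspaces of the $T_x^\vartheta$. On a component involving $k$ blocks,
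$$k(1-\cos\vartheta)\le\mathcal L\le k .$$
Choose $k_0$ so large that the components with $k>k_0$ contribute at most $\eta^2/16$ to $\mathsf E(P_{t_0}(f-\mathsf Ef))^2$.

Let $\alpha=\pi/(2m')$ be a second small angle, assume $\sup u\le\alpha^2$, and put $\mathbf T=\prod_xT_x^\alpha$. On a component with $k\le k_0$, either $\mathbf T\ge7/8$ or $\sum_x(1-T_x^\alpha)\ge1/8$. So on these components
$$1\le2\mathbf T^4+64k_0(1+k_0)\sum_x(1-T_x^\alpha)^2(1+\mathcal L)^{-1}.$$
By Lemma 3.4 for the angle $\alpha$ and by (3.2),
$$\sum_x\|(1-T_x^\alpha)f\|_\vartheta^2\le\alpha^{4/5-o(1)}\Psi_\vartheta^2 .$$
Fix $\alpha$ so that the second term contributes at most $\eta^2/16$.

For the first term, Nelson's hypercontractive inequality gives $\|\mathbf Tg\|_{L^2}\le\|g\|_{L^p}$ with $p=1+\cos^2\alpha<2$. Interpolate $L^p$ between $L^1$ and $L^2$. With the Efron–Stein and Hölder inequalities we get, for some $a=a(\alpha)\in(0,1)$,
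$$\operatorname{Var}(\mathbf T^2f)\le\sum_x\|\mathbf T^2\iota_x\|_{L^2}^2\le|\mathsf E\iota|^{2a}\Big(\sum_x\|\mathbf T\iota_x\|_{L^2}^2\Big)^{1-a}.$$
Since $\mathbf T^2\le C(\alpha)(1+\mathcal L)^{-1}$, the last sum is at most $C(\alpha)\Psi_\vartheta^2$. It now suffices to take $\eta'$ small. ∎

### 4.2. The square-root trick

A *thickening family* is a finite sequence $(A_t,A'_t)$, $t=0,1,2,\dots$, of pairs of connection events that are compatible for $t\ge5$. We require each of the sets $D,X,Y,Y'$ at index $t+1$ to contain the corresponding set at index $t$, as well as its two vertical unit translates.

**Proposition 4.2.** *For every $a>0$ there are $t_*$ and $\psi>0$ such that, for every thickening family defined up to $t_*$,*
$$\mathsf P_0(A_{t_*}^c)\ge a\ \text{ and }\ \mathsf P_0(A_{t_*}'^{\,c})\ge a\quad\Longrightarrow\quad\mathsf P_0\big((A_0\cup A_0')^c\big)\ge\psi .$$

In particular, if $\mathsf P_0(A_0\cup A'_0)\to1$ along a sequence of families and $t\to\infty$, then $\max(\mathsf P_0(A_t),\mathsf P_0(A'_t))\to1$.

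*Proof.* Take $\eta'\le\vartheta_0^2$ from Proposition 4.1 with $\eta=a^2/2$. Throughout, $\sup u\le\eta'$. By (3.3), the probability of a connection event is a $C$-Lipschitz function of $u\in\ell^2$.

*An inequality for the influences.* For the event $A_t$ we claim that
$$|\mathsf E\iota|\le C|\mathsf A_Jq|+C\Big(\mathsf P_u(A_{t+J}\setminus A_{t-J})+\max_{j\le J}|u-\tau_ju|\Big)^{1/2}.\tag{4.1}$$
Let $f^j$ be the indicator obtained by translating both the triple and $u$ by $j$, evaluated on the same blocks. Pass from $u$ to $\tau_ju$ through their pointwise maximum. This shows that $\mathsf P(f\ne f^j)$ is at most $C$ times the bracket in (4.1).

The $\varphi_x$ are centred, bounded and local. Hence
$$\sum_x\big(\mathsf E[(f-f^j)\varphi_x]\big)^2\le C\,\mathsf P(f\ne f^j),\qquad |\mathsf E(f^j\varphi_x)|\le C\sum_{|y-x|\le C}(\tau_j\mathsf E\iota)_y .$$
Add the two contributions to $w_x$, average over $j<J$, and use parts (b) and (c) of Proposition 3.5. This proves (4.1).

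*Finding a good thinning.* Let $\zeta>0$ be small and $k_0=\lceil\zeta^{-3}\rceil+1$. Choose integers $J_1,\dots,J_{k_0}$ with $J_k\ge k_0J_{k+1}$ and $J_{k_0}$ large. Start from $u=0$ and $t=t_*$. At stage $k$, with $J=J_k$, do the following.

1. Decrease $t$ by at most $4J/\zeta$ so that $\mathsf P_u(A_{t+J}\setminus A_{t-J})\le\zeta$. This is possible by the pigeonhole principle.
2. Let $u$ follow the equation $\dot u=\mathsf A_J^*\mathsf A_Jq(u)$ for time $\zeta$, where $q$ refers to $A_t$.

The equation has a solution because $q$ is polynomial in finitely many coordinates of $u$. Its speed is at most $C$, by (3.3). We have $|u|\le Ck_0\zeta$ and $\sup u\le Ck_0J_{k_0}^{-1/2}$ throughout. The latter is at most $\eta'$ if $J_{k_0}$ is large. Take $t_*$ so large that $t$ stays above $J_1+5$.

The probability $\mathsf P_u(A_t^c)$ never decreases, and during the flow it grows at rate $|\mathsf A_Jq|^2$. Since $k_0\zeta^3>1$, there is a moment at which $|\mathsf A_Jq|<\zeta$.

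At that moment the bracket in (4.1) is at most $C\zeta$. Indeed, the current stage has changed $u$ by at most $C\zeta$, and an earlier stage $k'$ contributes at most $C\zeta J_k/J_{k'}$ to $|u-\tau_ju|$. For small $\zeta$ we get $|\mathsf E\iota|\le\eta'$.

*Removing the thinning.* Both $A_t^c$ and $A_t'^{\,c}$ still have probability at least $a$. Proposition 4.1 therefore gives $\mathsf P_u((A_t\cup A'_t)^c)\ge a^2/2$.

The union $A_t\cup A'_t$ is itself a connection event. By (3.3), the function $\sqrt{\log(e/P)}$ of the probability $P$ of its complement is $C$-Lipschitz in $u$. Since $|u|$ is bounded in terms of $a$, we obtain $\mathsf P_0((A_t\cup A'_t)^c)\ge\psi(a)>0$. Finally, $A_0\cup A_0'\subset A_t\cup A_t'$. ∎

## 5. Continuity of the phase transition

From now on $u=0$. Uniqueness is stated in [GKP] for the supercritical regime. We need it at every radius, so we recall the argument.

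**Lemma 5.1.** *Almost surely, $C(\Phi,2)$ has at most one unbounded component.*

*Proof.* The number of such components is constant, by (G1). Take a large disc $B$. By the ergodic theorem, with high probability the number of zeros in $B$ is of the order of its area, a vanishing fraction of them lie within distance $5$ of $\partial B$, and their barycentre lies in the concentric disc of half the radius.

Keep the zeros near $\partial B$ almost fixed. Move some of the others to a ring of spacing $1/2$ at depth $3$, and use the rest to restore the sum. By (G3), such configurations have positive conditional probability. In them, all zeros of $B$ that are adjacent to outside zeros are connected within $B$.

If the number of unbounded components were finite and at least two, this would reduce it with positive probability. If it were infinite, we would obtain, with positive probability, a disc joining at least three unbounded components of the graph outside it. The counting argument of Burton and Keane [BK] excludes this. ∎

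**Lemma 5.2.** *Suppose that $C(\Phi,2)$ percolates with positive probability. Then, along some sequence $a\to\infty$, the probability that it contains a circuit in $B(0,60a)$ surrounding $B(0,10a)$ tends to $1$.*

*Proof.* By Lemma 5.1, we can choose non-decreasing integers $m=m_n\to\infty$, with $m_{10n}\le2m_n$ and $m_n=o(n)$, such that the following *local uniqueness* event has probability tending to $1$: any two occupied paths from $\Lambda_{200m}$ to $\partial\Lambda_{n/2}$ are connected within $\Lambda_{n/2}$. Below, *likely* means that the probability tends to $1$.

*Reaching a side.* By ergodicity, $\Lambda_m$ is likely to meet the unbounded component. So it is likely to be connected, by discs centred in $\Lambda_{2n}$, to the union of the four half-planes at distance $n+2m$.

Apply Proposition 4.2 twice, each time enlarging all the sets by $m$. By symmetry, this reduces four half-planes to two and then to one. Define
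$$E_n^k(a,b)=A\big([-3n,n]\times[-3n-km,3n+km],\ \Lambda_{km},\ [n,\infty)\times[a,b]\big).$$
Stopping a chain at its first disc that meets the line $\{\operatorname{Re}z=n\}$, we see that $E_n^3(-3n,3n)$ is likely.

From now on we thicken the domain and the interval only vertically, so that the right side stays fixed. Proposition 4.2 says that if $E_n^k(a,c)$ is likely and $a<b<c$, then one of $E_n^{k+1}(a-m,b+m)$ and $E_n^{k+1}(b-m,c+m)$ is likely, uniformly in $b$.

*Locating the exit.* By reflection symmetry, $E_n^4(-m,3n+m)$ is likely. Split this interval at each integer, and take the last one for which the upper event is likely. This gives $\alpha_n\in[-m,3n+m]$ such that both
$$E_n^5(\alpha_n-m,\,3n+2m)\qquad\text{and}\qquad E_n^5(-2m,\,\alpha_n+m+1)$$
are likely.

Put $\beta_n=\alpha_n+100m_n\in[99m_n,4n]$. Since $\beta_n$ grows at most linearly, there are infinitely many $n$ with $\beta_{10n}\le11\beta_n$. We restrict to these $n$. Bisect the second interval at scale $10n$ five times. We find an interval $I$ of length at most $\beta_n/2$ such that $E_{10n}^{10}(I)$ is likely.

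*Gluing.* Translate the first event at scale $n$ upwards by $100m$, and also take the mirror image of the translate. Local uniqueness joins the two resulting paths. So it is likely that $[-3n,n]\times[-4n,4n]$ contains an occupied path through $\Lambda_{n/2}$ whose ends lie on the line $\{\operatorname{Re}z=n\}$, one above height $\beta_n/2$ and one below $-\beta_n/2$. This path is connected to $\Lambda_{105m}$.

Translate $E_{10n}^{10}(I)$ so that its right side lies on the same line and $I$ is centred at height $0$. Its source is then centred at a point $v$ with $\operatorname{Re}v=-9n$ and $a:=|v|\in[9n,41n]$. Its path starts outside the box above, stays in $\{\operatorname{Re}z\le n\}$, and ends between the two ends of the first path. The two paths must meet.

Hence $B(0,200m)$ and $B(v,200m)$ are likely to be connected within $B(0,100n)$. By isotropy, the same holds for any two points at distance $a$. Use this for the $240$ segments of length $a$ along $\partial\Lambda_{30a}$, together with local uniqueness at their endpoints. Each path stays within $12a$ of its segment, so we obtain the required circuit. ∎

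**Lemma 5.3.** *Under the conclusion of Lemma 5.2, $C(\Phi,r')$ percolates for some $r'<2$.*

*Proof.* Let $a$ be a large term of the sequence, and put $\delta=\delta_{\lceil a\rceil}$. By Lemma 2.2(b), with probability close to $1$ no pair of zeros in $B(0,61a)$ has distance in $[4-8\delta,4]$. The circuit then persists at radius $2-4\delta$, in $B(0,61a)\setminus B(0,9a)$.

For $z\in\mathbb Z^2$, let $\mathcal C_z$ be the event that the zeros of $\sum_{|y-az|\le100a}F_y$ produce such a circuit around $az$ at radius $2-3\delta$. If $az$ is $a$-regular, Lemmas 2.1 and 2.3 match these zeros with those of $F$ in $B(az,62a)$, up to distance $\delta$. Two things follow.

- $\mathsf P(\mathcal C_z)\to1$ along the sequence.
- If $az$ is $a$-regular, then $\mathcal C_z$ implies a circuit of $C(\Phi,r')$, where $r'=2-2\delta$.

Apply Lemma 3.2, with $K=1$, on the lattice of mesh $a$. Declare the ball of radius $200$ around $z$ bad if $\mathcal C_z$ fails. For $k>200$, declare the ball of radius $k$ bad if some $\mathsf B(y,\ell)$ occurs with $|y-az|\le a$, $\ell\ge a$ and $\lceil\ell/a\rceil=k-200$. The hypotheses hold for large $a$.

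With probability at least $1-Ce^{-\rho}$ we get a set $\Omega$ at scale $a\rho$, each of whose boundary points is surrounded by an occupied circuit of diameter at most $122a$. For large $\rho$, no vacant path can then cross from $B(0,a\rho/2)$ to the outside of $B(0,3a\rho)$.

Thus vacant connections at radius $r'$ decay exponentially. By the Borel–Cantelli lemma, some ball is surrounded by no vacant circuit, and this ball meets an unbounded occupied component. ∎

*Proof of Theorem 1.1.* Scale the plane so that $r_c=2$. If the model percolated with positive probability, Lemmas 5.2 and 5.3 would give $r_c<2$. This proves the first statement.

The function $\theta$ is a decreasing limit of continuous non-decreasing functions, so it is right-continuous. It vanishes on $(0,r_c]$. For $r>r_c$ we use the argument of [vdBK]. By uniqueness, an origin in the unbounded component is joined by a finite chain to the unbounded component at a radius in $(r_c,r)$. Almost surely this chain survives a small decrease of $r$, so $\theta$ is left-continuous at $r$. ∎

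## 6. Concluding remarks

Proposition 4.2 concerns events of probability close to one, which is all that Theorem 1.1 requires. We have not proved box-crossing estimates at $r_c$, nor the absence of an unbounded vacant component there.

The comparison question of [BY], whether $r_c(\Phi)$ is smaller than the critical radius of the Poisson process of the same intensity, is also not settled here. Theorem 1.1 shows that, whatever the answer, the rigidity of $\Phi$ does not make the transition discontinuous.

## Appendix. Proof of Proposition 3.3

We choose a *route* $\Sigma$ and a set $\Omega$ as in Lemma 3.2. If $A$ fails we *fill* the route, and if $A$ holds we *clear* it. The new configuration will satisfy the following.

- **Fill.** Every site within distance $1$ of $\Sigma$ has a non-deleted square and a zero within $1/4$ of it. Every old zero $a$ within distance $3$ of $\Omega^c$ has a new zero within $\mu(a)$. No further square is deleted.
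- **Clear.** No zero lies within distance $3$ of $\Sigma$. Every new zero within distance $3$ of $\Omega^c$ lies within $\mu(a)$ of an old zero $a$. The deleted squares are unchanged.

### A.1. The route

Usually we choose a centre $o\in B(x,20R)$ and a radius $\rho\in[4R,22R]$ with $B(x,2R)\subset B(o,\rho)$. These depend only on $x$, $R$, the triple, and whether $A$ holds. The route then consists of one or two segments $[z_i,o]$, whose *tips* $z_i$ lie on $\partial\Omega$. In the *tipless* cases there is no $\Omega$, and the route consists of at most four segments in $B(x,700R)$.

*Suppose $A$ fails.* Join consecutive centres along a chain through the pivotal ball. Each of $X$ and $Y\cap D$ either meets $B(x,10R)$ or is joined to $B(x,2R)$ by a path in $O^-\cap D$. There are three cases.

- If both sets meet $B(x,100R)$, let $\Sigma$ be a segment joining them in this ball. This case is tipless.
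- Otherwise, if one of them meets $B(x,10R)$, take $o$ in that intersection and $\rho=12R$.
- Otherwise take $o\in D\cap B(x,2R)$ and $\rho=4R$.

In the last two cases, stop the remaining one or two paths when they first hit $\Omega$. Their endpoints are the tips. Since $D$ is convex, $\Sigma\subset D$, and filling the route makes $A$ hold.

*Suppose $A$ holds.* There are two tipless cases. If $X$ meets $B(x,100R)$ and has side at most $400R$, take $\Sigma=\partial X$. If $Y$ has type II, meets $B(x,100R)$ and has width at most $400R$, take $\Sigma=Y\cap D$. In both cases, clearing the route destroys $A$.

Otherwise at most one of $X,Y$ meets $B(x,100R)$. Let $\Xi$ be the complement of their interiors. By (2.1), $O^+\setminus\operatorname{int}B(x,2R)$ does not connect. So there is a closed polygon $\Gamma$, disjoint from this set and from $X\cup Y$, which winds around $X$. It meets $B(x,2R)$, because $A$ holds.

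If a corner of $X$, or of a type II set $Y$, lies in $B(x,20R)$, let $o$ be that corner and $\rho=22R$. Otherwise take $o\in\Xi\cap B(x,2R)$ and $\rho=4R$. In both cases $\Xi\cap B(o,3\rho)$ is star-shaped about $o$.

Finitely many excursions of $\Gamma$ outside $\Omega$ leave $B(o,3\rho)$. Close each of them by two segments to $o$. By star-shapedness, $\Gamma$ is homologous in $\Xi$ to the sum of these loops, so one of them winds around $X$. Let $\Sigma$ consist of its two segments.

After clearing, this loop is vacant. It separates the interior of $X$ from that of $Y$, which is connected and unbounded. Hence $A$ fails.

### A.2. A model function

There are constants $\Delta\ge100$, $c_0$ and $C$ such that every route admits a weighted function $G$ with the following properties.

- $|G|\le C$, and all components of $\{|G|\le c_0\}$ have diameter at most $1/10$.
- For filling, $G$ vanishes at all sites within distance $1$ of $\Sigma$, and has a multiple zero at each point of $\Delta\mathbb Z^2$.
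- For clearing, $G$ has no zero within distance $4$ of $\Sigma$.

To see this, take $\Delta^2=2\pi k/\kappa$ with $k$ a large integer. Let $\sigma$ be the Weierstrass function of $\Delta\mathbb Z^2$. The modulus of $\sigma(z)^{2k}e^{-\kappa|z|^2/2}$ is periodic. For each lattice point $p$ whose $\Delta$-square is within distance $10$ of $\Sigma$, multiply this function by
$$\prod_{j\le k}\big(1-v_{p,j}^2/(z-p)^2\big),\qquad |v_{p,j}|\le\Delta .$$

For filling, let the points $p+v_{p,j}$ include the at most $C\Delta<k$ required sites of that square, and set the other $v_{p,j}$ to zero. For clearing, choose all $p\pm v_{p,j}$ at distance greater than $4$ from $\Sigma$. This is possible because the excluded area is only $O(\Delta)$.

Each factor is $1+O(|z-p|^{-2})$, and these errors are uniformly summable along four segments. Hence $|G(z)|$ is comparable to the product of the distances from $z$ to its boundedly many zeros in $B(z,1)$. The claims follow.

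### A.3. The good event

We choose constants $L\ll L_1\ll L_2\ll L_3\ll L_4$, in this order and depending on $K$, and assume $R\gg L_4$. Constants written $C_*$ may depend on $L$, $L_1$ and $L_2$.

Call a site $v$ *enclosed* if there is a set as in Lemma 3.2, with centre $v$ and radius $L_3$, whose boundary avoids the balls $B(y,\ell)$ for which $\mathsf B(y,\ell)$ occurs and $L\le\ell\le L_3$. This event depends on the blocks in $B(v,4L_3)$.

Let $K_1$ correspond to $K$ in Lemma 3.2. Apply that lemma with $5K_1$ in place of $K$. For $L$ large and then $L_3$ large, a site fails to be enclosed with probability at most $\frac12e^{-4K_1L_3}$.

Now declare $B(v,4L_3)$ bad if $v$ is not enclosed. Also declare $B(y,4\ell)$ bad if $\mathsf B(y,\ell)$ occurs and $L\le\ell\le20R$. Let $\mathcal G$ be the event that $\Omega$ exists for these bad balls, for both choices of $(o,\rho)$. By Lemma 3.2 it has the required probability, and it depends on the blocks in $B(x,400R)$.

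Assume $\mathcal G$ and $\lambda_x\le20R$, and consider a case with tips. No $\mathsf B(y,\ell)$ with $\ell\ge L$ and $|y-z_i|\le4\ell$ occurs. The site $v_i$ nearest to $z_i$ is enclosed. Let $\mathcal U$ be the union of the enclosing sets. Then the tips and all points of $\partial\mathcal U$ are $L$-regular.

Put $d(z)=\min_i|z-v_i|$, so that $\{d\le L_3\}\subset\mathcal U\subset\{d\le2L_3\}$.

### A.4. The target field

*The deep part of the route.* Let $\Sigma'=\bigcup_i[v_i,o]$. Define
$$\mathcal K=\{y:\ d(y)\ge L_1,\ \operatorname{dist}(y,\Sigma')\le d(y)/10\},\qquad \Omega^e=\{z:\operatorname{dist}(z,\Omega^c)\le50\},$$
$$\mathcal N=\{z:\operatorname{dist}(z,\Sigma)\le\Delta',\ d(z)\ge2L_1\},\qquad \Sigma^*=\{z:\operatorname{dist}(z,\Sigma)\le2\Delta,\ d(z)\ge3L_1\}.$$
Here $\Delta'$ is a large constant depending only on $\kappa$. The set $\mathcal N$ is covered by the squares of $\mathcal K$.

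A point $w\in[z_i,o]$ is at distance at least $|w-z_i|/4$ from $\Omega^c$. It follows that
$$|z-y|\ge c\,(L_1+d(z)+d(y))\tag{A.1}$$
when $y\in\mathcal K$ and $z\in\Omega^e$. The definition of $\mathcal K$ gives the same bound when $y\notin\mathcal K$ and $z\in\Sigma^*$.

Put
$$F^1=\sum_{y\notin\mathcal K}F_y+\Pi(\mathbf 1_{\mathcal N}G).$$
Regularity of the tips gives $M_y\le(L+d(y)+2)^2$. So (A.1) yields, for large $L_1$,
$$|F^1-F|\le e^{-c(L_1+d)^2}\ \text{ on }\Omega^e,\qquad |F^1-G|\le c_0/2\ \text{ on }\Sigma^*.\tag{A.2}$$
For the second bound we used $\Pi G=G$ and the choice of $\Delta'$.

The function $F^1$ grows at most quadratically with the distance to the tips. By stability it is bounded below at some point near each tip. After a magnetic translation to a tip, it therefore lies in a compact family of non-zero weighted functions. In particular, it has at most $C_*$ zeros within any fixed multiple of $L_1$ from the tips.

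*The shallow part of the route.* Let $\Sigma_i$ be the part of $[z_i,o]$ within $20L_1$ of $z_i$. The rest of $\Sigma$ lies in $\{d\ge4L_1\}$. We move at most $C_*$ zeros $a_j$ of $F^1$ to new positions $a_j'$, each pair lying near a common tip.

- For filling, the $a_j'$ are the sites within distance $1$ of the $\Sigma_i$. For each of them, take one zero $a_j$ from a component of $\{|G|<c_0\}$ that contains a point of $\Delta\mathbb Z^2$. Use distinct components, near $[z_i,o]$ and at distance between $24L_1$ and $CL_1$ from $z_i$. By (A.2) and Rouché's theorem, each of these components retains a zero. No zero in $\Omega^e$ is removed.
- For clearing, the $a_j$ are all the zeros within distance $4$ of the $\Sigma_i$. Send them to a point within $30L_1$ of $z_i$, outside $\Omega^e$ and at distance greater than $4$ from $\Sigma$. Such a point exists by the third property of $\Omega$.

All these points lie in $\{d\le L_2\}$, where $L_2=CL_1$. Put
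$$\Theta(z)=\prod_j\frac{z-a_j'}{z-a_j},\qquad F^2=F^1\Theta .$$
On $\{d\ge2L_2\}$ we have $1/C_*\le|\Theta|\le C_*$ and $|\Theta-1|\le C_*/d$. By the maximum principle, $F^2$ also lies in a compact family of non-zero weighted functions near each tip.

By (A.2), the zeros of $F^2$ already have the properties required for filling or clearing, with room to spare. However, $F^2-F^1$ decays too slowly to be produced by a local move.

*Localization.* Put $H=F^2-F^1$ and $F^*=F^1+\Pi(\mathbf 1_{\mathcal U}H)$. Regularity of $\partial\mathcal U$ gives $|F^1(w)|\le C_*(1+\operatorname{dist}(w,\partial\mathcal U))^2$. Treating the cases $d(w)\ge L_3/2$ and $d(w)<L_3/2$ separately, we get
$$|H(w)|\le C_*L_3^{-1}\,(1+\operatorname{dist}(w,\partial\mathcal U))^3 .$$
Now $F^*-F^1=\Pi(\mathbf 1_{\mathcal U}H)$ and $F^*-F^2=-\Pi(\mathbf 1_{\mathcal U^c}H)$. Hence, on $B(y,30)$,
$$|F^*-\Theta_yF^1|\le C_*L_3^{-1}e^{-\kappa\operatorname{dist}(y,\partial\mathcal U)^2/8},\tag{A.3}$$
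where $\Theta_y=\Theta$ if $y\in\mathcal U$ and $\Theta_y=1$ otherwise.

### A.5. Realizing the target

The move does three things. It rotates $W_y$ by $\pi/2$ for $y\in\mathcal K$. It rotates $W_y$ by a small angle $\alpha$ at the other sites with $d(y)\le L_4$. When filling, it also resamples $U_y$ at the sites within distance $3$ of $\Sigma'$. The move is determined by the case and the $v_i$, so there are at most $CR^4$ moves.

Write $\alpha_y$ for the angle at $y$. Write the fresh noise as $W'=W''+h$, where on $Q_y$
$$h=\sqrt{\kappa/\pi}\;(\mathbf 1_{\mathcal N}G+\mathbf 1_{\mathcal U}H)/\sin\alpha_y .$$
The new field is then $F^*+E$, where
$$E=\sum_{y\notin\mathcal K}(\cos\alpha_y-1)F_y+\sum_y\sin\alpha_y\,F_y''.$$
With a small constant $c_1$ depending only on $\kappa$, we require
$$M_y''\le\alpha\ \text{ if }d(y)\le L_4,\qquad M_y''\le c_1(1+\operatorname{dist}(y,\Sigma))\ \text{ for the other }y\in\mathcal K .\tag{A.4}$$

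*The probability.* Condition (A.4) defines a symmetric set. By independence and the Gaussian tails of $M_y$, its white-noise measure is at least $e^{-CR}/C'$. Also $\|h\|_{L^2}^2\le CR+C'$. In both bounds the coefficient of $R$ depends only on $\kappa$.

By the Cameron–Martin formula, translating a symmetric set by $h$ multiplies its measure by at least $e^{-\|h\|^2}$. The resampled squares are all non-deleted with probability at least $2^{-CR}$. All our requirements therefore hold with probability at least $e^{-C_0R}/C'$.

*The error.* Under (A.4), the sites with $d(y)\le L_4$ contribute at most $C(L_4)\,\alpha\,e^{-\kappa d^2/8}$ to $E$. By (A.1), the other sites contribute at most $e^{-c(L_4+d)^2}$ on $\Omega^e$. The same bound holds on $\{d\le L_4/2\}$. On $\Sigma^*$ they contribute at most $Cc_1\le c_0/8$. We choose $L_3$, then $L_4$, then $\alpha$, and check two zones.

*The zone $\{d\le4L_2\}$.* Here (A.3) and the bounds on $E$ make $F^*+E$ as close to $F^2$ as we wish. By compactness and Hurwitz's theorem, their zero sets are then as close as we wish. We ask for a distance smaller than $\delta_\ell$, where $\ell=\lceil L+5L_2\rceil$.

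By (A.2), the zeros of $F^1$ near $\Omega^c$ are within the corresponding stability distance of those of $F$. The total displacement is at most twice that distance, and so lies within the margins.

*The zone $\{d\ge3L_2\}$.* On $B(y,30)$ write $F^*+E=\Theta_y(F^1+E_y)$. The factor $\Theta_y$ has no zeros or poles there, and it equals $1$ unless $d(y)\le2L_3$.

Suppose $B(y,30)\subset\Omega^e$. Apply Lemma 2.3 from the nearest point among the tips and $\partial\mathcal U$. It makes $F$ stable at $y$ with tolerance $\varepsilon_\ell$, where
$$\ell\le L+2+\min\big(d(y),\operatorname{dist}(y,\partial\mathcal U)\big).$$
The errors in (A.2), (A.3) and $E$ have Gaussian decay and small prefactors, whereas $\varepsilon_\ell=e^{-\ell^{3/2}}$. So $|F^1+E_y-F|<\varepsilon_\ell$, and Lemma 2.1 keeps the zeros within their margins.

Suppose instead $B(y,30)\subset\Sigma^*$. Then $|F^1+E_y-G|<c_0$, so the new zeros are matched with those of $G$ up to distance $1/10$.

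Together the two zones give all the requirements for filling or clearing.

*The tipless cases.* Resample all the noise in $B(x,800R)$, and take the target $\Pi(\mathbf 1_{\mathcal N}G)$, with $\mathcal N$ the $\Delta'$-neighbourhood of $\Sigma$. Impose the second condition of (A.4) at every resampled site. When filling, resample the $U_y$ near $\Sigma$ as before.

Since $\lambda_x\le20R$, the remaining old noise contributes at most $e^{-cR^2}$ near $\Sigma$. The new field is therefore within $c_0$ of $G$ there, and the same probability bound applies. ∎
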